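\documentclass[11pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,euscript,palatino}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\kk}{\Bbbk}
\newcommand{\AS}{\EuScript A}
\newcommand{\BS}{\EuScript B}
\newcommand{\CS}{\EuScript C}
\newcommand{\DS}{\EuScript D}
\newcommand{\IS}{\EuScript I}
\newcommand{\KS}{\EuScript K}
\newcommand{\VS}{\EuScript V}
\newcommand{\PB}{\mathbf P}
\newcommand{\AB}{\mathbf A}
\newcommand{\one}{\mathbf 1}
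\newcommand{\Pres}{\mathrm{Pr}}
\newcommand{\BN}{\mathrm{BN}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Cone}{\operatorname{Cone}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\br}[1]{\llbracket #1\rrbracket}

\begin{document}

\title{Categorifying the skein algebra of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every compact oriented surface we construct a monoidal stable $\infty$-category over $\mathbb F_2$ whose Grothendieck ring is the Kauffman bracket skein algebra. A framed link in the thickened surface gives an object which refines its Khovanov homology, and stacking links gives the tensor product. When the surface has boundary, morphisms are computed by categorical idempotents, and a quotient categorifies Muller's skein algebra of a marked surface.
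\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

Much of what is known about Khovanov homology beyond uncolored links in $\R^3$ rests on categorical idempotents. The categorified Jones-Wenzl projectors \cite{CK12,Roz14} account for colored strands, Rozansky's minimal projectors \cite{Roz10} account for 1-handles, and Hogancamp \cite{Hog20} obtains both from a single bar construction. Using the minimal projectors, Hogancamp, Rose and Wedrich \cite{HRW24} attach a dg category to each oriented surface $\Sigma$ with boundary. It categorifies the Kauffman bracket skein module of $\Sigma\times[0,1]$.

This skein module is an algebra, in which links are multiplied by stacking, and D.~Thurston \cite{Thu14} asked for a monoidal categorification of it. Khovanov homology dictates the product of two multicurves: lay one over the other and take the cube of resolutions. The difficulty is to extend this rule to morphisms, coherently enough that complexes can be multiplied and the result is associative. Queffelec and Wedrich \cite{QW21} conjectured such a product in the setting of $\mathfrak{gl}_2$ foams; their construction, completed by Queffelec \cite{Que22}, involves an additional semisimplification. The authors of \cite{HRW24} expect derived categories to be the natural home for the product, and leave its construction open. Allegretti, Kim and Shan \cite{AKS25} answered Thurston's question in genus zero by a different route, through Coulomb branches.

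In this paper we construct the product for all surfaces, closed ones included.

\subsection{Summary}
\label{ss:summary}

Let $\Sigma$ be a compact connected oriented surface, and let $\Pi$ be a finite, possibly empty, set of disjoint oriented intervals in $\partial\Sigma$. A \emph{tangle} is a framed unoriented tangle in $\Sigma\times[0,1]$, presented by a diagram on $\Sigma$ with any number of endpoints on $\Pi$. Endpoints may slide along $\Pi$ but may not pass each other. The product $TT'$ is formed by placing $T$ over $T'$, with the endpoints of $T$ preceding those of $T'$ on each interval. The \emph{skein algebra} $\Sk(\Sigma,\Pi)$ is the $\Z[v^{\pm1}]$-algebra spanned by isotopy classes of tangles, modulo
\[
X=vX_++v^{-1}X_-,\qquad\qquad T\sqcup\bigcirc=-(v^2+v^{-2})\,T.
\]
Here $X_\pm$ are the two smoothings of a crossing of $X$. For $\Pi=\emptyset$ this is the usual Kauffman bracket skein algebra.

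\begin{theorem}\label{thm:main}
There is a monoidal stable $\infty$-category $(\CS(\Sigma,\Pi),\star)$, linear over $\mathbb F_2$ and equipped with a grading shift $v$, together with an object $\br T$ for each tangle $T$, such that the following hold.
\begin{enumerate}
\item Up to isomorphism $\br T$ depends only on the isotopy class of $T$, and
\[
\br T\star\br{T'}\ \cong\ \br{TT'}.
\]
\item Each crossing gives an exact triangle $v^{-1}\br{X_-}\to\br X\to v\br{X_+}$, and
\[
\br{T\sqcup\bigcirc}\ \cong\ v^2\br T[-1]\oplus v^{-2}\br T[1].
\]
\item The assignment $T\mapsto\br T$ induces an isomorphism of $\Z[v^{\pm1}]$-algebras
\[
\Sk(\Sigma,\Pi)\ \cong\ K_0(\CS(\Sigma,\Pi)).
\]
\item Up to monoidal equivalences which preserve the objects $\br T$, the category does not depend on the choices made in its construction.
\end{enumerate}
\end{theorem}

In particular the homotopy category of $\CS(\Sigma,\Pi)$ is a triangulated monoidal categorification of the skein algebra.

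Section \S\ref{s:rigid} contains the local input. Superimposing planar diagrams in a disc defines functors between Bar-Natan's categories, and we show that each of these has a contractible space of automorphisms (Proposition \ref{prop:rigid}). A diagram of such functors is therefore homotopy coherent as soon as it commutes up to isomorphism.

In \S\ref{s:construction} we cut $\Sigma$ into discs along many parallel copies of a system of walls, and draw $r$ independent layers of curves. This gives a multisimplicial category $\BS^r$. Superposition merges layers, and after passing to the colimit the layers can also be separated (Proposition \ref{prop:segal}). Together these two facts make the colimit of $\BS^1$ monoidal.

In \S\ref{s:K0} we define the objects $\br T$ and compute the Grothendieck ring.

Finally, \S\ref{s:idempotents} treats surfaces with boundary by means of the idempotents $\PB_C$ and $\AB_C$ of \cite{Hog20}. The minimal projector computes the morphism complexes, which turn out to be those of \cite{HRW24} (Theorem \ref{thm:hom}). The Jones-Wenzl projector computes morphisms in a monoidal quotient, whose Grothendieck ring is Muller's skein algebra (Theorem \ref{thm:muller}). That algebra is a quantum cluster algebra after localization, under the hypotheses recalled in \S\ref{ss:muller}.

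\subsection{Some remarks on the construction}
\label{ss:remarks}

Several of the ideas used here have appeared elsewhere. Pinning down maps between tangle complexes by the scarcity of their automorphisms goes back to Khovanov \cite{Kh06} and Bar-Natan \cite{BN05}. The vanishing of negative Ext groups is used to produce higher coherences for the braiding on Soergel bimodules in \cite{LMRSW24}. Resolving a wall by its parallel copies is the bar construction underlying \cite{GHW22,HRW24} and the blob complex \cite{MW12}. The passage from layers to a monoidal structure follows Leinster's version \cite{Lei00} of Segal's method. What is new is the combination of Propositions \ref{prop:rigid} and \ref{prop:segal}, which produces the product without a coherent functoriality theorem for link homology.

\begin{remark}
We work in characteristic two. This makes the only nonzero scalar equal to $1$, lets dots slide through crossings without sign, and allows the regrading below. We do not obtain a categorification over $\Z$. We also do not construct a $t$-structure, so we say nothing about the positivity which motivated \cite{Thu14}.
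\end{remark}

\section{Layered diagrams and their functors}
\label{s:rigid}

\subsection{Notation}
\label{ss:notation}

Let $\kk=\mathbb F_2$, and let $\VS$ be the derived $\infty$-category of $\Z$-graded $\kk$-vector spaces. We write $v$ for the shift of the internal grading and $[1]$ for suspension, and we set
\[
q:=v^2[-1].
\]
An object of $\VS$ is \emph{pure} if it is a direct sum of copies of powers of $q$. A graded $\kk$-linear category $\AS$ will be regarded as a dg category with pure morphism complexes, by placing morphisms of degree $j$ in the bidegree of $q^j$. No signs arise, since the characteristic is two.

Let $\Pres$ be the symmetric monoidal $\infty$-category of presentable $\VS$-linear $\infty$-categories and colimit preserving linear functors. We use the following standard facts \cite{HTT,HA}. The tensor product $\otimes$ of $\Pres$ preserves colimits in each variable. A colimit in $\Pres$ is the limit of the corresponding diagram of right adjoints. The derived category $D(\AS)$ of a dg category lies in $\Pres$, we have $D(\AS)\otimes D(\AS')\simeq D(\AS\otimes\AS')$, and functors $D(\AS)\to D(\AS')$ are bimodules. The symbol $\Hom$ always denotes the morphism object in $\VS$.

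\begin{lemma}\label{lemma:pure}
Let $\AS$ be a graded $\kk$-linear category, and let $F,G:D(\AS)\to D(\AS')$ be functors such that $\Hom(Fx,Gy)$ is pure for all $x,y\in\AS$. Then the space of natural transformations $F\to G$ is discrete. Its elements are the families of homotopy classes $Fx\to Gx$, for $x\in\AS$, which are natural up to homotopy.
\end{lemma}
\begin{proof}
By the bar resolution, this space is the totalization of the cosimplicial space with terms
\[
\prod_{x_0,\dots,x_s}\Map_\VS\big(\AS(x_0,x_1)\otimes\cdots\otimes\AS(x_{s-1},x_s),\ \Hom(Fx_0,Gx_s)\big).
\]
Mapping spaces between pure objects are discrete. So the totalization is the equalizer of the two maps from the term $s=0$ to the term $s=1$.
\end{proof}

\subsection{Bar-Natan's categories}
\label{ss:BN}

Let $A=\kk[x]/(x^2)$, with $x$ in degree 2. For a finite set $p$ in the boundary of an oriented disc, let $\BN(p)$ be Bar-Natan's category of crossingless tangles with boundary $p$ and dotted cobordisms \cite[\S 11.2]{BN05}. A cobordism $S$ with $d$ dots has degree $|p|/2-\chi(S)+2d$. Put $\DS(p):=D(\BN(p))$. A \emph{matching} is a crossingless tangle without closed components.

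A circle is isomorphic to $q\oplus q^{-1}$, so $\DS(p)$ is also the derived category of the full subcategory of matchings. If two matchings $a,b$ glue to form $m$ circles, then
\begin{equation}\label{eq:homs}
\Hom(a,b)\ \cong\ q^{|p|/2-m}A^{\otimes m}.
\end{equation}
These morphisms are generated by dots and by saddles between matchings. By \eqref{eq:homs}, the degree zero part of $\End(a)$ is $\kk$. If $a$ and $b$ differ by a saddle, then that saddle is the only nonzero morphism $a\to b$ of degree at most one.

To a crossing we assign the cone of the saddle,
\begin{equation}\label{eq:crossing}
\br X:=\Cone\big(v^{-1}q\,X_+\to v^{-1}X_-\big).
\end{equation}
Its terms are $vX_+$ and $v^{-1}X_-$. Planar composition extends this to a complex $\br T\in\DS(p)$ for each tangle diagram $T$ in the disc, which is Khovanov's complex with a regrading. By \cite{BN05} it is invariant under the second and third Reidemeister moves, and a curl multiplies it by $(v^3[-1])^{\pm1}$. Hence it is an invariant of framed tangles. Up to homotopy a dot slides along a strand through any crossing.

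\begin{definition}
An \emph{operation} is a tangle diagram $W$ in a disc with holes. If the holes carry the point sets $p_1,\dots,p_l$ and the outer boundary carries $p$, then planar composition gives a functor
\[
\br W:\DS(p_1)\otimes\cdots\otimes\DS(p_l)\to\DS(p).
\]
A \emph{braid} is an operation with one hole which is a composite of crossings between adjacent boundary points.
\end{definition}

Inserting operations into holes corresponds to composing functors. The second and third Reidemeister moves on $W$ do not change the isomorphism class of $\br W$. In particular braids act by equivalences.

\begin{lemma}\label{lemma:sweep}
Suppose that $W'$ is obtained from $W$ by moving a strand across a hole, over all the strands which end on that hole, or under all of them. Then $\br W\cong\br{W'}$.
\end{lemma}
\begin{proof}
We may assume that the disc contains only the hole, the strands which join it to the outer boundary, and the moving strand. Then each of $W,W'$ is obtained by applying a braid to a crossingless operation which places one extra arc beside the hole. Hence, for matchings $a$ and $b$,
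\begin{equation}\label{eq:extra arc}
\Hom(\br Wa,\br Wb)\ \cong\ \Hom(a,b)\otimes A,
\end{equation}
where $\br W(f)$ corresponds to $f\otimes1$. The same holds for $W'$.

The diagrams $W(a)$ and $W'(a)$ are related by second Reidemeister moves, which give an isomorphism $\varphi_a:\br Wa\to\br{W'}a$. In particular $\Hom(\br Wa,\br{W'}b)$ is pure. By Lemma \ref{lemma:pure} it remains to see that $\varphi$ commutes up to homotopy with dots and saddles.

A dot on $a$ slides out to a point of the outer boundary, where it commutes with every morphism. If $s:a\to b$ is a saddle, then $\br W(s)$ and $\varphi_b^{-1}\circ\br{W'}(s)\circ\varphi_a$ are both nonzero elements of degree one in \eqref{eq:extra arc}. There is only one such element.
\end{proof}

\subsection{Layered operations}
\label{ss:layered}

\begin{definition}
Let $W_1,\dots,W_r$ be crossingless operations without closed strands, drawn in general position in the same disc, so that the holes of each are disjoint from all the others. Placing $W_i$ over $W_j$ whenever $i<j$ gives an operation $W$. We call $W$ \emph{layered}, with \emph{layers} $W_i$. The case $r=0$ is allowed.
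\end{definition}

\begin{proposition}\label{prop:rigid}
Let $W$ be a layered operation.
\begin{enumerate}
\item The isomorphism class of $\br W$ is unchanged if each layer is moved by its own isotopy of the disc, relative to the outer boundary.
\item The space of automorphisms of $\br W$ is contractible. The same is true of any external tensor product of functors of this form.
\end{enumerate}
\end{proposition}
\begin{proof}
Make the holes small. A generic isotopy of one layer then changes $W$ by second and third Reidemeister moves and by the moves of Lemma \ref{lemma:sweep}. This proves (1).

For (2), draw the disc as a rectangle with all outer boundary points on its top side. By (1) we may place the layers side by side in the lower half, and use the upper half to shuffle their strands into the given order. Thus $\br W\cong\br\beta\circ\br U$, where $\beta$ is a braid and $U$ is crossingless with no closed strands. As $\br\beta$ is an equivalence, it is enough to treat $U$.

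The functor $\br U$ sends tuples of matchings to crossingless tangles, so Lemma \ref{lemma:pure} applies. The automorphisms of $\br U$ therefore form a discrete space, and an automorphism $\psi$ is determined by its values on tuples $y$ of matchings. Suppose that $U(y)$ consists of a matching $a$ and $m$ circles. Then
\[
\End(U(y))\ \cong\ \End(a)\otimes\End_\kk(A^{\otimes m}).
\]
Each circle passes through a hole. By naturality, $\psi_y$ commutes with a dot on each circle, so it lies in $\End(a)\otimes A^{\otimes m}$. The degree zero part of this algebra is $\kk$, and so $\psi_y=1$.

For an external tensor product the same argument applies to the disjoint union of the discs.
\end{proof}

\section{Constructing the monoidal category}
\label{s:construction}

\subsection{Walls and patterns}
\label{ss:walls}

If $\Sigma$ has boundary, put $\Sigma^\circ:=\Sigma$. If $\Sigma$ is closed, choose an open disc $\mathbb D\subset\Sigma$ and put $\Sigma^\circ:=\Sigma\smallsetminus\mathbb D$.

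\begin{definition}
A \emph{cut system} is a finite set $\Gamma$ of disjoint properly embedded arcs in $\Sigma^\circ$, with endpoints off $\Pi$, which cut $\Sigma^\circ$ into discs. If $\Sigma$ is closed we require $\Gamma\neq\emptyset$. The \emph{walls} are the arcs of $\Gamma$ together with, in the closed case, the circle $\partial\mathbb D$.
\end{definition}

Let $I$ be the product of one copy of $\Delta^\op$ for each wall. For $\kappa\in I$, replace each wall $w$ by $\kappa_w+1$ parallel copies, numbered from one side to the other. In the closed case the copies of $\partial\mathbb D$ are concentric circles in the closure of $\mathbb D$, and all arcs are prolonged radially until they reach the innermost circle.

The resulting graph cuts $\Sigma$ into discs, called \emph{cells}. Its edges are called \emph{segments}. A face map of $I$ erases one copy of a wall, and a degeneracy doubles one copy. When the innermost circle is erased, the arcs are shortened so that they end on the next circle. The direction in which copies are numbered is immaterial, since reversal is an automorphism of $\Delta$.

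\begin{definition}
A \emph{pattern with $r$ layers} is a finite set of points on each segment and on each interval of $\Pi$, taken up to isotopy, with a label in $\{1,\dots,r\}$ attached to each point. The labels must increase weakly along each interval of $\Pi$; on the segments they are arbitrary. Let $P^r_\kappa$ be the set of these patterns.
\end{definition}

The sets $P^r_\kappa$ form a multisimplicial set. Erasing a copy of a wall deletes the points on all erased segments, and concatenates the segments which that copy separated. Doubling a copy duplicates its points, and leaves empty the short segments created between the two new copies.

Given a pattern and a cell $E$, let $p_i(E)$ be the set of points with label $i$ on the boundary of $E$. Here $E$ is regarded as an abstract disc, so one segment may occur twice in its boundary. Define
\begin{equation}\label{eq:Br}
\BS^r_\kappa\ :=\ \bigoplus_{P^r_\kappa}\ \bigotimes_{E}\ \bigotimes_{i=1}^r\DS(p_i(E))\ \in\ \Pres.
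\end{equation}
In particular $\BS^0_\kappa=\VS$.

\subsection{Gluing, merging and splitting}
\label{ss:three functors}

Let $\Delta_+$ be the category of ordered sets $\{1,\dots,r\}$, $r\geq0$, and weakly increasing maps. It is monoidal under concatenation. There are three kinds of functors between the categories \eqref{eq:Br}.

\begin{enumerate}
\item[(G)] \emph{Gluing.} A morphism $\kappa\to\kappa'$ of $I$ gives $\BS^r_\kappa\to\BS^r_{\kappa'}$, acting on each layer separately by crossingless operations. When a copy of a wall is erased, the tangles in the cells which coalesce are glued. When a copy is doubled, the new thin cells are filled with parallel strands.
\item[(M)] \emph{Merging.} A morphism $f:\{1,\dots,r\}\to\{1,\dots,s\}$ of $\Delta_+$ gives $\BS^r_\kappa\to\BS^s_\kappa$. It applies $f$ to the labels. In each cell $E$, and for each $j$, it acts by the layered operation with one layer for each $i\in f^{-1}(j)$. That layer is a single small copy of $E$, joined to the points $p_i(E)$ by radial strands.
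\item[(S)] \emph{Splitting.} The functor $\BS^{r+s}_\kappa\to\BS^r_\kappa\otimes\BS^s_\kappa$ forgets how the first $r$ labels are interleaved with the last $s$. It maps each summand of \eqref{eq:Br} identically onto a summand of the target.
\end{enumerate}

\begin{proposition}\label{prop:coherent}
These functors assemble into an oplax monoidal functor
\[
\Delta_+\to\Fun(I,\Pres),\qquad r\mapsto\BS^r,
\]
where the target has the pointwise tensor product and the oplax structure is (S). The required coherences are unique up to a contractible space of choices.
\end{proposition}
\begin{proof}
Call a functor between tensor products of the $\BS^r_\kappa$ \emph{standard} if it is a composite of tensor products of identities and functors of types (G), (M), (S).

Restricted to a summand, a standard functor is an external tensor product of functors $\br W$, one for each cell and label of the target. Each $W$ is layered. Indeed, gluing joins only points with the same label, and merging always places smaller labels over larger ones. There are no closed strands, since every strand of the glued diagram leads to a hole or to the outer boundary. Moreover, the layer of $W$ with label $i$ is isotopic to the crossingless operation by which the underlying morphism of $I$ acts on label $i$. It does not depend on the stage at which any merging was done.

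By Proposition \ref{prop:rigid}(1), the following identities therefore hold up to isomorphism. The functors (G) are functorial in $I$, the functors (M) are functorial in $\Delta_+$, and the two kinds commute. The functors (S) are natural with respect to both, coassociative, and counital.

Let $\KS$ be the monoidal $\infty$-category whose objects are the words in the symbols $\BS^r_\kappa$, and whose mapping spaces are the components of the mapping spaces of $\Pres$ which consist of standard functors. It comes with a monoidal functor $\KS\to\Pres$. The component of a functor is the classifying space of its automorphisms, so by Proposition \ref{prop:rigid}(2) these components are contractible. Thus $\KS$ is an ordinary monoidal category, in which isomorphic functors have become equal.

The identities above say exactly that $r\mapsto\BS^r$ is an oplax monoidal functor $\Delta_+\to\Fun(I,\KS)$ of ordinary categories. Compose it with $\KS\to\Pres$.
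\end{proof}

By uniqueness, the coherences among the functors (G) agree with the evident associativity isomorphisms of planar composition.

\subsection{The tensor product}
\label{ss:product}

Put $\widehat\CS^{\,r}:=\colim_I\BS^r$. Since $I$ is sifted, the functor $\colim_I:\Fun(I,\Pres)\to\Pres$ is monoidal. So $r\mapsto\widehat\CS^{\,r}$ is an oplax monoidal functor $\Delta_+\to\Pres$.

\begin{proposition}\label{prop:segal}
The splitting functors $\widehat\CS^{\,r+s}\to\widehat\CS^{\,r}\otimes\widehat\CS^{\,s}$ are equivalences.
\end{proposition}
\begin{proof}
By coassociativity, it is enough to show that the total splitting $\BS^r\to(\BS^1)^{\otimes r}$ induces an equivalence on colimits for every $r$. This map lies over the map $P^r\to(P^1)^r$ which remembers, on each segment, only the number of points with each label. The summand of \eqref{eq:Br} attached to a pattern depends only on these numbers, and so do the functors (G). In other words $\BS^r$ is obtained from $(\BS^1)^{\otimes r}$ by pulling back the indexing of the summands along $P^r\to(P^1)^r$.

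Factor this map by forgetting the order of the labels on the copies of one wall at a time. Let $\pi:Q\to Q'$ be the step belonging to a wall $w$. Fix all indices other than $\kappa_w$, so that $Q$ and $Q'$ become simplicial sets. We claim that $\pi$ is a simplicial homotopy equivalence over $(P^1)^r$.

Orient $w$, and define $\sigma:Q'\to Q$ by arranging the labels in increasing order on every segment of every copy of $w$. The structure maps in the direction $\kappa_w$ erase or double copies of $w$, but they never concatenate two segments belonging to a copy of $w$. Hence $\sigma$ is simplicial, and clearly $\pi\sigma$ is the identity.

A simplex of $Q\times\Delta^1$ is a pattern together with a weakly increasing function from the set of copies of $w$ to $\{0,1\}$. Send it to the pattern obtained by sorting the labels on the segments of those copies where the function is $1$. For the same reason as before this is a simplicial map. It is a homotopy from the identity to $\sigma\pi$, and it does not change the number of points with a given label on any segment. This proves the claim.

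Since $\sigma$ and the homotopy lie over $(P^1)^r$, they lift to the simplicial categories indexed by $Q$ and $Q'$. So $\pi$ induces an equivalence on colimits in the direction $\kappa_w$, and hence on colimits over $I$.
\end{proof}

Also $\widehat\CS^{\,0}=\VS$. Thus $r\mapsto\widehat\CS^{\,r}$ is a monoidal functor $\Delta_+\to\Pres$, which is the same thing as an associative algebra in $\Pres$.

\begin{definition}\label{def:big}
Let $\widehat\CS=\widehat\CS(\Sigma,\Pi;\Gamma)$ be the category $\widehat\CS^{\,1}$ with this monoidal structure. Its tensor product $\star$ is the composite
\[
\widehat\CS\otimes\widehat\CS\ \xleftarrow[\ \simeq\ ]{\ \mathrm{(S)}\ }\ \widehat\CS^{\,2}\ \xrightarrow{\ \mathrm{(M)}\ }\ \widehat\CS.
\]
\end{definition}

\begin{remark}
When $\Sigma$ has boundary no segments are ever concatenated, and one could work with sorted patterns throughout. For closed $\Sigma$ this is impossible, because the concatenation of two sorted segments need not be sorted.
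\end{remark}

\subsection{Changing the cut system}
\label{ss:independence}

\begin{proposition}\label{prop:independence}
Up to monoidal equivalence, $\widehat\CS(\Sigma,\Pi;\Gamma)$ does not depend on $\Gamma$ or on $\mathbb D$.
\end{proposition}
\begin{proof}
The construction is unchanged by isotopies of the walls, and any two discs $\mathbb D$ are isotopic. So only $\Gamma$ matters.

We first compare a cut system $\Gamma$ with $\Gamma'=\Gamma\cup\{\gamma\}$, where $\gamma$ is an arc disjoint from $\Gamma$. Allow the index $\kappa_\gamma=-1$, meaning that there is no copy of $\gamma$. The proof of Proposition \ref{prop:coherent} applies to the enlarged index category. So erasing all copies of $\gamma$ gives a monoidal functor
\begin{equation}\label{eq:erase}
\widehat\CS(\Sigma,\Pi;\Gamma')\to\widehat\CS(\Sigma,\Pi;\Gamma).
\end{equation}
To see that it is an equivalence, take $r=1$ and fix all indices except $\kappa_\gamma$. We construct an extra degeneracy for the resulting augmented simplicial category.

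Let $E$ be the cell for $\Gamma$ which contains $\gamma\subset\Sigma^\circ$. The endpoints of $\gamma$ divide $\partial E$ into two intervals. If $\Sigma$ has boundary, let $J$ be either of them. If $\Sigma$ is closed, choose one which contains a copy of an arc of $\Gamma$, and let $J$ be what remains of it after removing the pieces of circle segments at its two ends. Number the copies of $\gamma$ starting from the side facing $J$.

Now insert a new first copy of $\gamma$, parallel and very close to $J$. In the closed case, prolong it closely alongside the two radial walls which begin at the ends of $J$, and leave empty the circle segments between it and these walls. Give the new copy one point for each point which it runs alongside. Fill the thin cells behind it with parallel strands, and keep the old tangles in the cells on its other side.

Erasing the new copy recovers the original object. The insertion does not depend on the old copies of $\gamma$, so it commutes with erasing or doubling them. Inserting twice is the same as inserting once and then doubling the new copy. These are the identities for an extra degeneracy. They hold coherently by Proposition \ref{prop:rigid}, as before. A split augmented simplicial object is a colimit diagram, so \eqref{eq:erase} is an equivalence.

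It remains to connect any two cut systems $\Gamma_0,\Gamma_1$ by adding and removing arcs. We use the surgery of \cite{Hat91}. Make the systems transverse. If they meet, follow an arc of $\Gamma_1$ from an endpoint to its first intersection with an arc $\gamma\in\Gamma_0$. Split $\gamma$ at this point, and lead both halves to the boundary along the path just followed. This gives arcs $\gamma_1,\gamma_2$ disjoint from $\Gamma_0$. Add them to $\Gamma_0$. The three arcs $\gamma,\gamma_1,\gamma_2$ cut off a disc which lies on only one side of $\gamma$, so removing $\gamma$ leaves a cut system. It has fewer intersections with $\Gamma_1$. Once the two systems are disjoint, both are contained in their union.
\end{proof}

\section{The Grothendieck ring}
\label{s:K0}

\subsection{The object associated to a tangle}
\label{ss:objects}

Fix a product neighborhood of each wall. A \emph{placement} is a choice of one or more parallel copies of each wall within these neighborhoods. Let $T$ be a diagram which is in general position with respect to a placement of index $\kappa$. The complexes $\br{T\cap E}$ define an object of $\BS^1_\kappa$, and we write $\br T$ for its image in $\widehat\CS$.

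\begin{lemma}\label{lemma:objects}
Up to isomorphism, $\br T$ depends only on the isotopy class of the framed tangle $T$. Moreover $\br T\star\br{T'}\cong\br{TT'}$.
\end{lemma}
\begin{proof}
Erasing a copy of a wall sends the object associated to $T$ to the object associated to $T$ for the coarser placement. Two generic placements have a common refinement, namely their union. So $\br T$ does not depend on the placement.

An isotopy of framed tangles can be broken into planar isotopies and framed Reidemeister moves, each supported in a disc so small that it misses some placement. Such a move takes place inside one cell, where it preserves the complex up to isomorphism.

Put $T$ and $T'$ in general position, with the endpoints of $T$ first on each interval. Give $T$ the label $1$ and $T'$ the label $2$. This defines a pattern with two layers and an object of $\BS^2_\kappa$. Splitting sends this object to the external product of the objects associated to $T$ and $T'$. Merging sends it, in each cell $E$, to the complex of a diagram which is isotopic to $T\cap E$ placed over $T'\cap E$.
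\end{proof}

\begin{definition}\label{def:small}
Let $\CS(\Sigma,\Pi)\subset\widehat\CS$ be the smallest full stable subcategory which contains $v^m\br c$ for all $m\in\Z$ and all crossingless tangles $c$.
\end{definition}

By \eqref{eq:crossing} this subcategory contains $\br T$ for every tangle $T$. It contains the monoidal identity $\br\emptyset$, and by Lemma \ref{lemma:objects} it is closed under $\star$.

\subsection{Detecting multicurves}
\label{ss:detect}

A crossingless tangle is \emph{reduced} if it has no contractible circle. To show that reduced tangles give independent classes, we use the functor underlying the link homology of Asaeda, Przytycki and Sikora \cite{APS04}. We include its construction over $\mathbb F_2$.

The category $\widehat\CS$ is a direct sum, according to the number of points on each interval of $\Pi$. Fix one nonzero summand; its total number of boundary points is even. Join these points in pairs by attaching disjoint bands to $\Sigma$, so as to obtain an oriented surface $\Sigma'$. The cores of the bands close each crossingless tangle $c$ to a multicurve $\bar c\subset\Sigma'$.

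The closure meets the cocore of each band exactly once, so it is in minimal position with respect to the cocores. It follows that $\bar c$ has no contractible circle if $c$ is reduced, and that reduced tangles with isotopic closures are isotopic. Let $\Lambda$ be the free abelian group on the isotopy classes of noncontractible simple closed curves in $\Sigma'$, and write $z_\alpha$ for the shift of a $\Lambda$-grading by such a class $\alpha$.

\begin{lemma}\label{lemma:APS}
There is an exact $\VS$-linear functor $F$, from the given summand of $\widehat\CS$ to $\Lambda$-graded objects of $\VS$, with the following property. If $c$ is reduced and $\bar c$ has $m_\alpha$ components in the class $\alpha$, then
\begin{equation}\label{eq:APS}
F\br c\ \cong\ \bigotimes_\alpha\big(q^{-1}z_\alpha\oplus qz_\alpha^{-1}\big)^{\otimes m_\alpha}.
\end{equation}
\end{lemma}
\begin{proof}
Let $Z$ be Khovanov's TQFT, with $Z(\bigcirc)=q^{-1}A$. A handle acts by $2x=0$, so $Z$ vanishes on cobordisms of positive genus. Extend $Z$ to unoriented cobordisms by declaring it to be zero on nonorientable ones, as in \cite{TT06}. This respects composition: if planar pieces glue to a nonplanar surface, then the composite of their maps contains a handle operator. It also respects Bar-Natan's relations, because cutting a nonseparating neck gives twice a dotted surface.

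On a noncontractible circle in the class $\alpha$, give $1\in A$ the degree $\alpha$ and give $x\in A$ the degree $-\alpha$. On a contractible circle both have degree $0$. Call the sum of the coordinates of a degree its \emph{weight}. Consider the elementary cobordisms inside a cell.

Births and deaths preserve the degree. A dot preserves the degree on a contractible circle, and lowers the weight on any other circle. A saddle from one circle to one circle acts by zero. A merge or split involving three noncontractible circles lowers the weight by one. In any other merge or split one circle is contractible, so the remaining two are both contractible or are isotopic. The formulas
\[
1\otimes1\mapsto1,\quad 1\otimes x\mapsto x,\quad x\otimes1\mapsto x,\quad x\otimes x\mapsto 0,\qquad 1\mapsto1\otimes x+x\otimes1,\quad x\mapsto x\otimes x
\]
then show that each term either preserves the $\Lambda$-degree or lowers the weight by two.

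So no cobordism raises the weight. The weight preserving part of $Z$ is therefore a functor, and it preserves $\Lambda$-degrees. Applying it to the closure of the glued tangle defines a functor on each $\BS^1_\kappa$. The functors (G) induce bijections between the components of the glued multicurves, and these bijections preserve isotopy classes and are compatible with composition. Thus we have a cocone on $\BS^1$, which defines $F$.
\end{proof}

For a link $L$, the homology of $F\br L$ is by construction the homology of \cite{APS04} with coefficients in $\mathbb F_2$, up to regrading.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Statement (1) is Lemma \ref{lemma:objects}. Statement (2) follows from \eqref{eq:crossing} and the isomorphism $\bigcirc\cong q\oplus q^{-1}$, applied inside a cell. Statement (4) is Proposition \ref{prop:independence}, since \eqref{eq:erase} sends $\br T$ to $\br T$.

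By (1) and (2), the assignment $T\mapsto\br T$ defines an algebra map $\Sk(\Sigma,\Pi)\to K_0(\CS(\Sigma,\Pi))$. It is surjective by Definition \ref{def:small}. The skein algebra is spanned by reduced crossingless tangles, so it remains to show that their classes are linearly independent over $\Z[v^{\pm1}]$.

We may work in one summand. The functor $F$ sends objects of $\CS(\Sigma,\Pi)$ to finite dimensional complexes, so its Euler characteristic is a $\Z[v^{\pm1}]$-linear map on $K_0$. By \eqref{eq:APS}, distinct reduced tangles are sent to distinct monomials in the elements $-(v^{-2}z_\alpha+v^2z_\alpha^{-1})$. These elements are algebraically independent over $\Z[v^{\pm1}]$.
\end{proof}

\section{Morphisms and categorical idempotents}
\label{s:idempotents}

Throughout this section $\Sigma$ has boundary. Recall from \cite[\S 3.3]{Hog20} that a counital object $C\to\one$ in a monoidal category determines complexes
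\[
\PB_C=(\cdots\to C^{\star2}\to C),\qquad\qquad\AB_C=\Cone(\PB_C\to\one),
\]
and that $\AB_C$ annihilates $C$ on both sides. We need two instances, both in Bar-Natan's monoidal category of $(n,n)$-tangles. Here $\star$ denotes composition of tangles.

For $n=2N$, take $C=\bigoplus_aq^Na\star a^\vee$, where $a$ runs over the matchings of $2N$ points and $a^\vee$ is the reflection of $a$. Then $\PB_C$ is Rozansky's \emph{minimal projector}. Its terms are
\[
\bigoplus_{a_0,\dots,a_l}q^N\,a_0\otimes\Hom(a_1,a_0)\otimes\cdots\otimes\Hom(a_l,a_{l-1})\otimes a_l^\vee,
\]
so it is the bar resolution of the category of matchings. If instead $C=\bigoplus_iqU_i$ is the sum of the Temperley-Lieb generators, then $\AB_C$ is the \emph{Jones-Wenzl projector}.

\subsection{The minimal projector and morphism complexes}
\label{ss:homs}

Let $c,c'$ be crossingless tangles with the same boundary, transverse to $\Gamma$. Double each cell along the part of its boundary which lies in $\partial\Sigma$, and draw $c$ on the front and $c'$ on the back. The result is a union of spheres with holes. Each $\gamma\in\Gamma$ contributes two holes, each carrying
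\[
n_\gamma=|c\cap\gamma|+|c'\cap\gamma|
\]
points. If every $n_\gamma$ is even, insert the minimal projector at each $\gamma$, placing the two halves $a_0$ and $a_l^\vee$ of each of its terms in the two holes. Evaluate the resulting closed diagrams by Khovanov's TQFT, and call the complex $R(c,c')$. If some $n_\gamma$ is odd, put $R(c,c')=0$.

\begin{theorem}\label{thm:hom}
Up to an overall power of $q$, we have $\Hom(\br c,\br{c'})\simeq R(c,c')$ in $\CS(\Sigma,\Pi)$.
\end{theorem}

These are the complexes used as morphism spaces in \cite{HRW24}. As shown there, their homology is finite dimensional in each bidegree.

\begin{proof}
Restrict $\BS^1$ to the diagonal $\Delta^\op\subset I$, which does not change the colimit, and write $\BS_\bullet$ for the resulting simplicial category. We use the descent theorem \cite[Theorem 4.7.5.2]{HA} in the following form. Suppose that for each structure map $u:\BS_n\to\BS_m$, with $u':\BS_{n+1}\to\BS_{m+1}$ the map which acts as $u$ on the copies numbered $1,2,\dots$ and keeps copy $0$, the base change map $d_0\circ(u')^R\to u^R\circ d_0$ is invertible. Here $R$ denotes the right adjoint. Then the monad of $\BS_0\to\widehat\CS$ is $d_0\circ d_1^R$.

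It is enough to check the hypothesis for faces and degeneracies. Call the cell between two consecutive copies of an arc a \emph{strip}. Gluing a strip containing a matching $s$ onto a cell has a right adjoint, which glues on $s^\vee$ with a shift. So if a copy of an arc borders a strip, the right adjoint of erasing that copy is the derived coend
\begin{equation}\label{eq:adjoint}
Y\ \longmapsto\ \int^s(Y\cdot s^\vee)\boxtimes s,
\end{equation}
up to shifts. In this formula $s$ is placed in the strip, and $s^\vee$ is glued to $Y$ on the other side of the restored copy. The right adjoint of doubling a copy applies $\Hom(\one,-)$ to the strip between the two new copies.

If $u'$ erases a copy, then at least three copies are present, and the erased one is not copy $0$. We can therefore choose the strip in \eqref{eq:adjoint} so that it does not border copy $0$. If $u'$ doubles a copy, the new strip does not border copy $0$ either. In both cases the formula for the right adjoint commutes with erasing copy $0$. This verifies the hypothesis.

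It follows that, up to shift,
\[
\Hom(\br c,\br{c'})\ \simeq\ \Hom_{\BS_0}(c,\,d_0d_1^Rc')\ \simeq\ \int^{s}\Hom_{\BS_0}(c,\ s\cdot c'\cdot s^\vee).
\]
Here $s=(s_\gamma)$, where $s_\gamma$ is a matching of $n_\gamma$ points, and $s_\gamma$ and $s_\gamma^\vee$ are glued to the two sides of $\gamma$. By \eqref{eq:homs}, the integrand is the evaluation of the doubled diagram with $s_\gamma$ and $s_\gamma^\vee$ in the two holes. Computing the coend by the bar resolution gives $R(c,c')$.
\end{proof}

\subsection{The Jones-Wenzl projector and marked surfaces}
\label{ss:muller}

A \emph{returning arc} of a crossingless tangle is an arc which is isotopic, relative to its endpoints, into one interval of $\Pi$. Let $\Sk^+(\Sigma,\Pi)$ be the quotient of $\Sk(\Sigma,\Pi)$ by the span of the crossingless tangles with a returning arc.

After adjoining $v^{1/2}$, this is Muller's skein algebra of the surface with one marked point for each interval \cite{Mul16}. Muller proves that if the marked surface is triangulable and has at least two marked points, then inverting the boundary arcs gives its quantum cluster algebra.

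Let $\IS\subset\CS(\Sigma,\Pi)$ be the smallest full stable subcategory containing all shifts of crossingless tangles with a returning arc. For a crossingless tangle $c'$, let $\AB\cdot c'\in\widehat\CS$ be the result of inserting a Jones-Wenzl projector next to each interval of $\Pi$.

\begin{theorem}\label{thm:muller}
The Verdier quotient $\CS^+:=\CS(\Sigma,\Pi)/\IS$ is monoidal, and
\[
K_0(\CS^+)\ \cong\ \Sk^+(\Sigma,\Pi)
\]
as algebras. For crossingless tangles $c,c'$ we have $\Hom_{\CS^+}(\br c,\br{c'})\simeq\Hom_{\widehat\CS}(\br c,\AB\cdot c')$.
\end{theorem}
\begin{proof}
After removing contractible circles, an innermost returning arc joins two adjacent endpoints. These remain adjacent when the tangle is multiplied by another one on either side. So the arc can be shrunk until it has no crossings, and then every resolution of the product has a returning arc. By Lemma \ref{lemma:objects}, $\IS$ is a two-sided tensor ideal. Hence $\CS^+$ is monoidal, and there is a surjective algebra map $\Sk^+(\Sigma,\Pi)\to K_0(\CS^+)$.

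For injectivity we refine Lemma \ref{lemma:APS}. A component of $\bar c$ which passes through a band is the only component in its isotopy class. So in each $\Lambda$-degree occurring in \eqref{eq:APS}, the classes which pass through bands and have nonzero coefficient are exactly those of $\bar c$. They determine the arcs of $c$. Let $F^+$ be the direct summand of $F$ in those degrees for which there is no returning arc. Then $F^+$ vanishes on $\IS$ and agrees with $F$ on reduced tangles without returning arcs. These tangles span $\Sk^+(\Sigma,\Pi)$, and the Euler characteristic of $F^+$ shows that their classes in $K_0(\CS^+)$ are independent.

Finally, the cone of $\br{c'}\to\AB\cdot c'$ is a filtered colimit of objects of $\IS$, because every term of $\AB_C$ other than $\one$ has a turnback. On the other hand, let $b$ be a crossingless tangle with a returning arc, shrunk into one cell. The proof of Theorem \ref{thm:hom} computes $\Hom(\br b,\AB\cdot c')$ by diagrams in which a turnback is attached to a Jones-Wenzl projector, so this complex is acyclic. Thus $\AB\cdot c'$ is the localization of $\br{c'}$ away from $\IS$. The objects of $\CS(\Sigma,\Pi)$ are compact in $\widehat\CS$, since the functors (G) preserve compact objects. So this localization computes morphisms in the Verdier quotient.
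\end{proof}

\subsection{Examples}
\label{ss:examples}

\begin{example}
If $\Sigma$ is a disc and $\Pi=\emptyset$, we may take $\Gamma=\emptyset$. Then $\widehat\CS=\VS$, and $\br L$ is the Khovanov complex of $L$ over $\mathbb F_2$.
\end{example}

\begin{example}
Let $\Sigma$ be an annulus with core $c$, cut along one arc. Theorem \ref{thm:hom} identifies $\End(\br c)$ with the Hochschild chain complex of $A$, whose homology is nonzero in every Hochschild degree. So $\CS(\Sigma,\emptyset)$ has more morphisms than the category of complexes over Bar-Natan's linear category of the annulus.
\end{example}

\begin{example}
Let $a,b$ be curves on a torus, with or without holes, which cross once, and let $c_\pm$ be the smoothings of $ab$. There are exact triangles
\[
v^{-1}\br{c_-}\to\br a\star\br b\to v\br{c_+},\qquad\qquad v^{-1}\br{c_+}\to\br b\star\br a\to v\br{c_-}.
\]
These lift the basic product formulas in the skein algebra of the torus.
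\end{example}

\begin{example}
Consider a crossing between two adjacent strands next to an interval of $\Pi$. One of its smoothings lies in $\IS$, so in $\CS^+$ the crossing can be removed at the cost of a shift by $v^{\pm1}$. Hence two arcs of a triangulation commute in $\CS^+$ up to a power of $v$. For the two diagonals of a quadrilateral, the triangle of Theorem \ref{thm:main}(2) lifts the quantum Ptolemy relation.
\end{example}

\end{document}
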